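\documentclass[aps,pra,onecolumn,notitlepage,amssymb,amsmath]{revtex4-1}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Exact freezing transition of ultrasoft bosons near the clustering threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground-state phase diagram of 2D ultrasoft bosons is usually obtained by comparing the
superfluid with a few candidate crystals. Even in mean-field theory, it has not been proved
that the modulated ground state is periodic or that the density jumps at the transition.
Here we prove both statements, with no variational Ansatz, for a generic repulsive soft core
supplemented by a short-range repulsion that makes the negative minimum of the Fourier
transform shallow. We show that the superfluid freezes directly into a perfect triangular
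supersolid, and that these are the only ground states at coexistence. In the shallow limit,
freezing occurs at a universal fraction $\lambda_*=0.9340\pm0.0003$ of the roton instability,
which replaces the single-mode value $6/7$. We also obtain the universal Bragg amplitude at
melting and the width of the solid-superfluid coexistence region. For arbitrary isotropic
potentials, $\lambda_*$ is the optimal upper bound on this fraction.
\end{abstract}

\maketitle

\section{Introduction}

A Bose fluid whose pair potential has negative Fourier components can lower its energy by
modulating its density while it remains phase coherent~\cite{gross,kn,pomeau}. This route to
supersolidity became experimentally relevant with the proposal of Rydberg dressing, which adds
a soft core to the contact interaction of a condensate~\cite{henkel}. In two dimensions,
mean-field calculations~\cite{kunimi,macri,prestipino} and quantum Monte Carlo
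simulations~\cite{macri,cinti} find a first-order transition to a triangular cluster crystal.

An analytical theory of this transition was given by Mendoza-Coto, Caetano and
D\'iaz-M\'endez~\cite{source}. They assumed a triangular lattice with an integer number of
particles per cluster and kept one shell of Fourier modes. This gave a melting criterion
independent of the potential, a quantum analog of the Lindemann ratio, and an estimate of the
solid-superfluid coexistence (SSC) region. Calculations of this kind cannot exclude structures
outside the trial family. The concern is real, since other patterns, quasicrystals among them,
are found for suitable isotropic potentials~\cite{quasi}.

Rigorous knowledge is more limited. Aftalion, Blanc and Jerrard~\cite{abj} studied the weak and
strong coupling limits in a box. The closest result to ours is due to Lewin and Nam~\cite{ln}.
They proved that the uniform solution of the infinite Gross-Pitaevskii problem ceases to be a
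ground state at a finite chemical potential, and they left open the periodicity of the new phase
and the order of the transition. Crystallization theorems exist for classical
particles~\cite{suto,theil}. Proofs were also announced recently for the 2D Coulomb
gas~\cite{ms} and for lamellae in sharp-interface models~\cite{reggiani}. None of these treats
the freezing of a quantum fluid.

In this work we solve the mean-field freezing problem for potentials close to the threshold of
cluster formation. Near this threshold the wave vectors of the density are confined to a thin
ring, as in the Landau theory of weak crystallization~\cite{am,lp}. The amplitude of the
modulation is not small, however, so the energy cannot be truncated. We first show that the
triangular pattern is optimal among all stationary fields with spectrum on the ring. We then
show that a perfect lattice remains the exact minimizer when the ring has a small nonzero width.
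To our knowledge this is the first proof of crystallization, and of a density jump, in the 2D
Gross-Pitaevskii theory with an isotropic pair potential.

\section{Method}

We use the Hamiltonian and the Fourier convention of Ref.~\cite{source},
\begin{equation}
\hat H=-\frac12\sum_i\nabla_i^2+U\sum_{i<j}v(x_i-x_j),\qquad
\hat v(k)=\int d^2x\,e^{-ik\cdot x}v(x).
\label{H}
\end{equation}
The mean-field grand potential per unit area of a condensate $\Psi$ with density
$\rho=|\Psi|^2$ is
\begin{equation}
\Omega=\overline{\tfrac12|\nabla\Psi|^2+\tfrac U2\,\rho\,(v*\rho)-\mu\rho},
\end{equation}
where the bar denotes the spatial mean. We admit every $\Psi$ of finite energy in a periodic
box of any size and shape. The competitors therefore include polycrystals, defective crystals,
phase mixtures and approximants of quasicrystals. A nonconstant phase only adds kinetic energy,
so we take $\Psi=\sqrt\rho$.

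Let $\rho_0=\mu/U\hat v(0)$ be the density of the superfluid. With $\alpha=U\rho_0$ and
$\rho=\rho_0(1+\eta)$,
\begin{equation}
U\Omega=-\tfrac12\hat v(0)\alpha^2+\tfrac\alpha8F[\eta],\qquad
F=I+4\alpha\,\overline{\eta\,(v*\eta)},\qquad
I=\overline{|\nabla\eta|^2/(1+\eta)}.
\label{F}
\end{equation}
The mean of $\eta$ is unconstrained. The freezing point $\alpha_f$ is the largest $\alpha$ for
which $F\ge0$ for all $\eta$. The roton instability lies at
$\alpha_r=\inf_{\hat v(k)<0}k^2/4|\hat v(k)|$.

We now specify the potentials. The soft core $w\ge0$ is radial and bounded. For large $r$ it is
smooth, with $|\nabla^jw|\le C_jr^{-5-j}$ for all $j\ge0$. We assume that $\hat w$ attains a
negative minimum $-g_c$ on a single circle $|k|=k_m$, with $\hat w''(k_m)>0$, as is generic for
cluster-forming potentials. The soft disc qualifies. Its transform $y=2\pi J_1(k)/k$ obeys
$y''+3y'/k+y=0$, so $y^2+y'^2$ decreases strictly and every extremum is nondegenerate. The
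potential $(1+r^6)^{-1}$ of Refs.~\cite{cinti,source} has the required decay. It is covered
given the familiar simple minimum of its transform, which we do not rederive.

We choose the unit of length so that $k_m=1$ and consider
\begin{equation}
v=w+g\,d,\qquad g=g_c-\kappa,\qquad 0<\kappa\ll1 .
\label{v}
\end{equation}
Here $d$ is either the contact interaction $\delta(x)$ or a bounded, radially nonincreasing
probability density supported in $|x|\le\kappa$. In the second case $v$ is bounded and purely
repulsive. In both cases $4\kappa\alpha_r=1+O(\kappa)$. We use the couplings
\begin{equation}
\lambda=4\alpha\kappa,\qquad \Lambda=4\alpha=\lambda/\kappa,
\end{equation}
with $\lambda<1$. The letters $c$ and $C$ denote positive constants independent of $\kappa$,
$d$ and the box.

Two preliminary facts are needed. The first is that minimizers are uniformly bounded. In each
box a minimizer exists, because the repulsion controls the particle number. The function
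$u=\sqrt{1+\eta}$ solves $-\frac12\Delta u+\alpha(v*u^2)u=\mu u$. At its maximum $u_m$ we thus
have $v*u^2\le\hat v(0)$. Since $\Delta u\ge-2\mu u_m$ and $\mu=O(1/\kappa)$, the mean of $u$ on
a circle of radius $r\le\kappa$ around that point is at least $u_m(1-\mu r^2/2)\ge u_m/2$.
Hence $gu_m^2/4\le\hat v(0)$. From now on we may assume $-1\le\eta\le M$ with $M$ fixed.

The second fact is a local form of the energy. Write $\hat v=m-\kappa-g(1-\hat d)$, where
$m=\hat w+g_c\ge0$. By Newton's theorem $\Lambda g(1-\hat d)=k^2\hat p$, where $p\ge0$ is
supported in $|x|\le\kappa$ and $\int p=O(\kappa)$. The function $m$ is $C^2$ at the origin and
smooth elsewhere. Interpolating with $m(0)-Ck^2$ near the origin, we obtain a smooth radial
$\tilde m\le m$. It vanishes only on the unit circle, and it equals $m$ at $k=0$ and for
$|k|\ge\frac12$. Put $\hat b=\operatorname{sgn}(|k|-1)\sqrt{\tilde m}$. This function is smooth
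and has a simple zero on the circle. Since $\hat b-\sqrt{g_c}$ lies in every Sobolev space, $b$
is a finite measure with finite moments of all orders. We conclude that
\begin{equation}
F[\eta]\ge\overline{e[\eta]},\qquad
e[\eta]=\frac{|\nabla\eta|^2}{1+\eta}-\lambda\eta^2+\Lambda(b*\eta)^2
-\nabla\eta\cdot(p*\nabla\eta),
\label{e}
\end{equation}
with equality if $\eta$ has no modes in $0<|k|<\frac12$.

\section{Results}

We call \emph{star} a set $\{\pm k_1,\pm k_2,\pm k_3\}$ of unit vectors with $k_1+k_2+k_3=0$.
The triangular pattern is $S(x)=2\sum_j\cos(k_j\cdot x)$, and it takes values in $[-3,6]$.
Since $\Delta S=-S$, an integration by parts gives, for $0\le a\le\frac13$,
\begin{equation}
I[aS]=\overline{aS\ln(1+aS)}=6a^2R(a),\qquad
R(a)=\frac16\int_0^1dt\;\overline{S^2/(1+taS)} .
\label{R}
\end{equation}
The function $R$ is strictly convex. We denote its minimum by $\lambda_*=R(a_*)$, and we set
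$\lambda_1=0.936$. Our main result is the following.

\medskip
\noindent\textbf{Theorem.} \emph{For each soft core $w$ there is $\kappa_0>0$ such that, for the
potential (\ref{v}) with $\kappa<\kappa_0$, there is a coupling
$\lambda_f=\lambda_*+O(\kappa)$ with these properties.}
\begin{enumerate}
\item[(i)] \emph{For $0<\lambda<\lambda_f$ the only minimizer of $F$ is the superfluid $\eta=0$.}
\item[(ii)] \emph{For $\lambda_f<\lambda\le\lambda_1$ the minimizers are exactly the
translations and rotations of one triangular crystal $\phi(x)=a_\kappa S(qx)+O(\kappa)$, with
$q=1+O(\kappa)$.}
\item[(iii)] \emph{At $\lambda=\lambda_f$ the minimizers are exactly the superfluid and the
translations and rotations of $\phi$. There $a_\kappa\to a_*$ as $\kappa\to0$, and the crystal
is strictly denser than the superfluid.}
\end{enumerate}

Sections~\ref{sA} and \ref{sB} solve the limit $\kappa\to0$. Sections~\ref{sC}--\ref{sE} treat
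$\kappa>0$, and Sec.~\ref{sF} gives the density jump.

\subsection{Universal constants of the quantum melting}\label{sA}

Equation~(\ref{R}) reads $R(a)=\E(1+aY)^{-1}$, where $Y=tS$ is distributed with the weight
$S^2/6$. The moments $\overline{S^n}$ count closed walks on the triangular lattice. For
$n=2,\dots,10$ they are
\[
6,\ 12,\ 90,\ 360,\ 2040,\ 10080,\ 54810,\ 290640,\ 1588356 .
\]
From $\E Y^n=\overline{S^{n+2}}/[6(n+1)]$ we find that $\E(Y-1)^n$ equals
$0,4,2,35,44,415,846,5887$ for $n=1,\dots,8$. With $y=(Y-1)/8\in[-\frac12,\frac58]$ we have
the identities
\begin{align}
R(\tfrac17)&=\tfrac78\,\E\Big[\sum_{n=0}^7(-y)^n+\frac{y^8}{1+y}\Big],\\
R'(\tfrac17)&=-\tfrac{49}{64}\,\E\Big[\sum_{n=0}^7(1-7n)(-y)^n-y^8\frac{55+48y}{(1+y)^2}\Big].
\end{align}
Bounding the factors that multiply $y^8$ by their values at the endpoints, we obtain
$0.93379<R(\frac17)<0.93422$ and $-0.0182<R'(\frac17)<0.0066$. Jensen's inequality with the
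weight $Y^2$ gives $R''\ge10/(1+3a)^3>2.44$ for $a\le\frac15$. Consequently
\begin{equation}
0.9337<\lambda_*<0.9343,\qquad 0.140<a_*<0.151,\qquad R(\tfrac15)>\lambda_1 .
\label{numbers}
\end{equation}

For $\lambda_*\le\lambda\le\lambda_1$ define
\begin{equation}
e_0(\lambda)=\min_{0<a\le1/3}6a^2[R(a)-\lambda]\le0 .
\end{equation}
Every $0<a<a_*$ gives a larger value than $a_*$. For $a\ge a_*$ the derivative is
$6a[2(R-\lambda)+aR']$, and the bracket has the positive derivative $3R'+aR''$. The minimizer
$a(\lambda)$ is therefore unique and nondegenerate. It satisfies $a(\lambda_*)=a_*$ and
$a_*\le a(\lambda)<\frac15$.

One consequence holds for any isotropic integrable potential with $\hat v(0)>0$. The state
$\eta=a_*S(kx)$ has $F=6a_*^2[\lambda_*k^2+4\alpha\hat v(k)]$, so
\begin{equation}
\alpha_f\le\lambda_*\alpha_r .
\label{general}
\end{equation}
It has long been understood that freezing precedes the roton
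instability~\cite{kn,pomeau}. The theorem shows that the constant in Eq.~(\ref{general}) is
the best possible.

\subsection{Optimal pattern on the ring}\label{sB}

For fields with $\Delta\eta=-\eta$, the first two terms of $e[\eta]$ have the same mean as
$W(\eta)$, where
\begin{equation}
W(y)=y\ln(1+y)-\lambda y^2=(1-\lambda)y^2-\tfrac12y^3+G(y),\qquad
G(y)=y\int_0^y\frac{s^2\,ds}{1+s}.
\label{W}
\end{equation}
The function $G$ is convex and nonnegative. Let $\eta\ge-1$ be any bounded random field with a
translation-invariant law and $\Delta\eta=-\eta$. We show that, for
$\lambda_*\le\lambda\le\lambda_1$,
\begin{equation}
\E\,W(\eta)\ge e_0(\lambda),
\label{ring}
\end{equation}
\emph{with equality only if almost every realization is $0$ or a rigid motion of
$a(\lambda)S$.} By ergodic decomposition we may assume that $\eta$ is ergodic.

\emph{The cubic moment.} Group the atoms of the spectral measure of $\eta$ into stars. The
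component on the $n$th star is $h_n=\sum_jz_je^{ik_j\cdot x}+\mathrm{c.c.}$ By ergodicity,
$|z_j|$ and $z_1z_2z_3$ are not random. Put $s_n=\E h_n^2=2\sum_j|z_j|^2$, and define $\tau_n$ by
$\tau_ns_n=\E h_n^3=12\operatorname{Re}z_1z_2z_3$. Then
\begin{equation}
s_n\ge\tfrac32\tau_n^2,\qquad \E\eta^3=\sum_n\tau_ns_n .
\label{cubic}
\end{equation}
The first relation is the inequality of arithmetic and geometric means.

For the second, let $g_1,g_2,g_3$ have spectra in an annulus $\big||k|-1\big|\le C/L$. This
annulus meets its translate by any of its own points in an area $O(L^{-2})$. The Schur test in
Fourier space then gives
\begin{equation}
\frac1{L^2}\Big|\int g_1g_2g_3\Big|\le
C\,\frac{\|\hat g_1\|_\infty}{L^2}\,\frac{\|g_2\|_2}{L}\,\frac{\|g_3\|_2}{L}.
\label{schur}
\end{equation}
Write $\eta=\eta'+r$, where $\eta'$ contains finitely many stars. Three unit vectors with zero
sum belong to one star, so the identity holds for $\eta'$. We multiply each factor of
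$\eta^3-\eta'^3=r(\eta^2+\eta\eta'+\eta'^2)$ by a band-limited cutoff $\varphi(x/L)\ge0$ and
apply Eq.~(\ref{schur}).

The Fourier coefficients of $r$ are controlled by the uniform Wiener-Wintner
argument~\cite{bourgain}. Average $re^{-ik\cdot x}$ over shifts in a disc of radius $T$, and
use the Cauchy-Schwarz inequality and the ergodic theorem. As $L\to\infty$, this bounds
$L^{-4}\|\hat g_1\|_\infty^2$ in mean by $C\sup_k\int|\hat1_T(k'-k)|^2d\sigma_r(k')$. Here
$1_T$ is the normalized indicator of the disc and $\sigma_r$ is the spectral measure of $r$. As
$T\to\infty$ the supremum tends to the largest atom of $\sigma_r$. This atom tends to zero as
$\eta'$ exhausts the stars, which proves Eq.~(\ref{cubic}).

\emph{Reduction to one star.} If no $\tau_n$ is positive, Eq.~(\ref{W}) gives
$\E W\ge(1-\lambda)\E\eta^2$ and we are done. Otherwise the largest $\tau_n$ is attained,
because $\sum_n\tau_n^2<\infty$. Call it $\tau$, and let $h$ be its component. Put
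$\zeta=\eta-h$ and $\sigma^2=\E\zeta^2$.

A function of $h$ has its spectrum in the lattice generated by the star of $h$, where $\zeta$
has no atoms. Moreover, the unit circle meets its translate by a nonzero vector of this lattice
only at points of the star. The spectral measure of $\zeta$ and any such translate of it are
thus mutually singular. These two observations and Eq.~(\ref{cubic}) give
\begin{equation}
\E(\zeta\,|\,h)=0,\qquad \E(\zeta^2\,|\,h)=\sigma^2,\qquad \E\zeta^3\le\tau\sigma^2 .
\end{equation}
In particular $h=\E(\eta\,|\,h)\ge-1$.

We now use $y\ln(1+y)=\int_0^1dt\,y^2/(1+ty)$. We expand the integrand about $h$ with its exact
remainder. The linear term has zero mean, and the Cauchy-Schwarz inequality gives
\begin{align}
\E\frac{\eta^2}{1+t\eta}-\E\frac{h^2}{1+th}
&=\E\frac{\zeta^2}{(1+th)^2(1+t\eta)}
\ge\frac{\big[\E\,\zeta^2/(1+th)\big]^2}{\E\,\zeta^2(1+t\eta)}
\ge\frac{\sigma^2}{1+t\tau}\Big[\E\frac1{1+th}\Big]^2,\\
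\E\frac1{1+th}&=1+t^2\,\E\frac{h^2}{1+th}\ge1+\frac{t^2\,\E h^2}{1+t\tau}
\ge1+\frac{3t^2\tau^2}{2(1+t\tau)} .
\end{align}
Integrating over $t$ and writing $1+\tau=e^s$, we arrive at
\begin{equation}
\E W(\eta)\ge\E W(h)+[K(\tau)-\lambda]\sigma^2,\qquad
\tau K(\tau)=\int_0^\tau\frac{(1+y+\frac32y^2)^2}{(1+y)^3}dy=\int_0^s(3\cosh s'-2)^2ds' .
\end{equation}

We claim that $K(\tau)>\lambda_1$ for all $\tau>0$. The last integral is at least
$s+s^3+\frac9{20}s^5$. For $\tau\le\frac12$ we also have
$\tau/s\le1+\frac s2+\frac{s^2}6+\frac{s^3}{24}+\frac{s^4}{100}$. Therefore
\begin{align}
\frac\tau s(K-\lambda_1)&\ge0.064-0.468s+0.844s^2-0.039s^3+0.44s^4\nonumber\\
&\ge0.0625-0.468s+0.884s^2>0 .
\end{align}
The second step uses $s^3\le s^2/8+2s^4$ and $s^4\ge s^2/8-1/256$, and the final quadratic has
negative discriminant. For $y\ge\frac12$ the $y$ integrand is at least $1$, so the claim extends
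to all $\tau$. Thus any weight outside the selected star raises the energy.

\emph{Symmetrization.} Choose the origin so that $z_j=|z_j|e^{i\Phi/3}$ with $|\Phi|\le\pi$.
The average of $h$ over the six rotations by multiples of $\pi/3$ is $aS$, with
$a=\frac13\cos(\Phi/3)\sum_j|z_j|\in[0,\frac13]$. This averaging is an orthogonal projection.
It does not increase $\overline{G(h)}$, by convexity. It does not decrease $\overline{h^3}$,
because $a^3\ge\cos^3(\Phi/3)\prod_j|z_j|\ge\cos\Phi\prod_j|z_j|$. Hence
\begin{equation}
\overline{W(h)}\ge6a^2[R(a)-\lambda]+(1-\lambda)\,\overline{(h-aS)^2}.
\label{sym}
\end{equation}
This completes the proof of Eq.~(\ref{ring}) and of its equality case.

Equation~(\ref{sym}) also bounds the second variation at $a=a(\lambda)$. Let
$u_A=\sum_jA_je^{ik_j\cdot x}+\mathrm{c.c.}$ The translations of $aS$ correspond to imaginary
$A_j$ with zero sum. Since $a(\lambda)$ is nondegenerate,
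\begin{equation}
\mathcal H(A)\equiv\tfrac12\overline{W''(aS)u_A^2}\ge
c\Big[\sum_j(\operatorname{Re}A_j)^2+\Big(\sum_j\operatorname{Im}A_j\Big)^2\Big].
\label{hess}
\end{equation}

\subsection{The crystal at finite depth}\label{sC}

Let $\lambda_*-\sqrt\kappa\le\lambda\le\lambda_1$. We look for a critical point of $F$ of the
form $\phi(x)=(aS+\kappa\chi)(qx)$, with $\frac1{10}\le a\le\frac15$ and $|q-1|\le\frac1{10}$.
The correction $\chi$ has all the symmetries of $S$ and no component on its star.

Let $\Pi$ be the projector that removes the star. The projected Euler-Lagrange equation has the
form $\mathcal L\chi=\mathcal N(\chi)$, with
\begin{equation}
\mathcal L=\Pi\big[\lambda\,m(-iq\nabla)-\kappa q^2\,\nabla\cdot(1+aS)^{-1}\nabla\big]\Pi .
\end{equation}
On the remaining reciprocal vectors $c\le m\le C$. The usual energy estimates then give
$\|\chi\|_{H^5}+\kappa\|\chi\|_{H^7}\le C\|\mathcal L\chi\|_{H^5}$, uniformly for small $\kappa$.
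The term $\mathcal N(0)$ is bounded in $H^5$. The other terms of $\mathcal N$ carry a factor
$\kappa$ and only first derivatives of $\chi$, or a factor $\kappa^2$ and second derivatives. On
bounded sets of the norm $\|\chi\|_{H^5}+\kappa\|\chi\|_{H^7}$, the map $\mathcal N$ into $H^5$
therefore has Lipschitz constant $O(\sqrt\kappa)$.

The contraction principle yields a solution $\chi$ that is bounded in $C^3$ and differentiable
in $(a,q,\lambda)$. Its energy is
\begin{equation}
F[\phi]=6a^2\big[q^2R(a)-\lambda+\Lambda m(q)\big]+O(\kappa).
\end{equation}
We minimize over $a$ and $q$ and call the minimum $F_c(\lambda)$. Since $m(q)\ge c(q-1)^2$, the
minimizer has $q=1+O(\kappa)$. Its amplitude tends to $a(\lambda)$, where we set
$a(\lambda)=a_*$ below $\lambda_*$. The minimum is thus interior. It follows that $\phi$ solves
the full Euler-Lagrange equation and is stationary under dilations. Note also that
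$\Lambda\,b*\phi$ is bounded in $C^3$, because $\hat b(q)=O(\kappa)$.

The continuous function $F_c$ changes sign within $O(\kappa)$ of $\lambda_*$. Let $\lambda_f$
be a zero of it. Let $\mathcal M$ be the set of rigid motions of $\phi$, and put
$F_0=\min(0,F_c)$. In the next two sections we prove that, for
$\lambda_f\le\lambda\le\lambda_1$ and small $\kappa$,
\begin{equation}
F[\eta]\ge F_0,\quad\text{with equality only if }\eta\in\mathcal M\cup\{0\}.
\label{goal}
\end{equation}

This identifies the minimizers in (i)--(iii). Indeed, Eq.~(\ref{F}) gives
$F_\lambda=(1-\lambda/\lambda_f)I+(\lambda/\lambda_f)F_{\lambda_f}$. For $\lambda<\lambda_f$
this is positive unless $\eta=0$. For $\lambda>\lambda_f$ it is negative on the crystal found
at $\lambda_f$, so Eq.~(\ref{goal}) forces $F_c(\lambda)<0$.

\subsection{Local comparison with a perfect crystal}\label{sD}

A slowly bent crystal is far from every member of $\mathcal M$, so the comparison must be local.
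We use windows of size $L=\kappa^{-1/4}$ centered at $z$, and we write $X=(x-z)/L$.

Three weights in $X$ are needed. The first, $\omega$, is a radial probability density obtained
by convolving $(1+X^2)^{-8}$ with the square of a band-limited Schwartz function. It is band
limited, it is comparable to $(1+|X|)^{-16}$, and its derivatives are $O(\omega)$. The other two
are $\omega_*=(1+|X|)^{-8}$ and $\gamma=e^{-X^2/2}/2\pi$. We write
$\langle f\rangle=\int\omega f\,d^2X$. The three weighted $L^2$ norms are $\|f\|$, $\|f\|_*$ and
$\|f\|_\gamma$. If $f$ has the periodicity of a slightly strained crystal, band limitation gives
$\langle f\rangle=\overline f$ and $\langle Xf\rangle=0$ exactly.

\emph{The best local fit.} Let $\psi_z$ minimize $\|\eta-\psi\|_\gamma$ over
$\psi\in\mathcal M\cup\{0\}$, and define
\begin{equation}
\zeta=\eta-\psi_z,\qquad D(z)=\|\zeta\|_\gamma,\qquad \nu(z)=\|\zeta\|_* .
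\end{equation}
For $\psi\in\mathcal M$ and $\xi=(t,\beta)\in\mathbb R^3$, let $\psi^\xi$ be $\psi$ translated by
$t$ and rotated about $z$ by the angle $\beta/L$. Its $\xi$ derivatives of order $n\le2$ are
$O((1+|X|)^n)$. The Gram matrix of the first derivatives is bounded below, both with the weight
$\gamma$ and on the disc $|X|\le1$.

Consider two crystals $\psi,\psi'$ whose fundamental waves have phases $\theta_j,\theta_j'$,
paired by proximity of the wave vectors. Up to $o(1)$, the mean of $(\psi-\psi')^2$ on the disc
is that of $4a^2\sum_j[1-\cos(\theta_j-\theta'_j)]$. It is small only if $\psi'=\psi^\xi$ with
$\xi$ small. Also, $0$ stays at a positive distance from $\mathcal M$. Taylor's formula then
gives, for all $\psi,\psi'\in\mathcal M\cup\{0\}$,
\begin{equation}
|\psi-\psi'|(x)\le C(1+|X|)\Big(\int_{|X'|\le1}(\psi-\psi')^2d^2X'\Big)^{1/2}.
\label{geom}
\end{equation}

Join $z$ to $z+LY$ by equally spaced points $z_0,\dots,z_n$, with $n=\lceil|Y|\rceil$, and apply
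Eq.~(\ref{geom}) to consecutive fits. The root mean square of $\eta-\psi_z$ on $|X-Y|\le1$ is
then at most $C(1+n)\sum_iD(z_i)$. Its square has mean over $z$ at most
$C(1+|Y|)^4\overline{D^2}$. Integrating against $\omega_*(Y)$, we get
\begin{equation}
\overline{\nu^2}\le C_0\overline{D^2}.
\label{chain}
\end{equation}

Fix a small $\epsilon_0$, and suppose that $D<\epsilon_0$ and $\psi_z\ne0$. All best fits then
lie in a small ball of $\xi$, on which $\|\eta-\psi^\xi\|^2_\gamma$ is strictly convex. The fit
is thus unique and is fixed by
\begin{equation}
\int\gamma\,\zeta\,\partial_\xi\psi^\xi\,d^2X=0 .
\label{orth}
\end{equation}
By the implicit function theorem it is $C^1$ in $z$, with $|\nabla_z\xi|\le C\nu/L$ and
$|\nabla_zD^2|\le C\nu^2/L$.

\emph{Removal of the linear term.} The energy of a window contains the term
$\langle e'[\psi]\zeta\rangle$, which is linear in $\zeta$ and has no sign. We cancel it with a
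divergence. Adding a divergence to obtain a local bound is the classical calibration method; see
Ref.~\cite{ms} for a recent discrete version.

For an even kernel $B$, the Irving-Kirkwood construction~\cite{ik} gives
\begin{equation}
f\,(B*f')-(B*f)\,f'=\dv\Theta_B(f,f'),\qquad
\Theta_B=\int B(dy)\,y\int_0^1dt\,f(x-y+ty)\,f'(x+ty).
\end{equation}
Since $\psi\in\mathcal M$ solves the Euler-Lagrange equation, $e'[\psi]\zeta=\dv j$, where
\begin{equation}
j(\psi;\zeta)=2\zeta\Big(\frac{\nabla\psi}{1+\psi}-p*\nabla\psi\Big)
+\Theta_b(2\Lambda\,b*\psi,\zeta)-\sum_i\Theta_p(\partial_i\psi,\partial_i\zeta).
\end{equation}
Put $J(z,\psi;\zeta)=\langle j\rangle$. Then $\langle e'[\psi]\zeta\rangle=\dv_zJ$ at fixed
$\psi$ and $\zeta$. We integrate by parts in the last term of $j$, and use the bounds of
Sec.~\ref{sC} and the finite moments of $b$. This gives
\begin{equation}
|J|+L|\nabla_zJ|+|\partial_\xi J(z,\psi^\xi;\zeta)|\le C\|\zeta\|_* .
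\label{Jb}
\end{equation}

The essential property is that $J$ vanishes on infinitesimal rigid motions,
\begin{equation}
J(z,\psi;\partial_\xi\psi^\xi)=0 .
\label{J0}
\end{equation}
To prove it, place the origin at a sixfold axis of $\psi$. For $\zeta=\partial_i\psi$ the
current is periodic, so $J_l$ is a constant $\Sigma_{il}$. For $\zeta=x_l\partial_i\psi$ the
current is $x_l\,j(\psi;\partial_i\psi)$ plus a periodic field, so
$J_n=z_l\Sigma_{in}+\text{const}$. Taking the divergence gives
$\Sigma_{il}=\langle e'[\psi](x_l\partial_i\psi)\rangle$, which is the derivative of $F$ under a
homogeneous strain.

The symmetry of the crystal makes $\Sigma$ a multiple of the identity. Stationarity under
dilations makes its trace zero. Hence $\Sigma=0$, which settles translations. For a rotation
about the origin, $J$ is then a constant vector with sixfold symmetry, so it is zero too.

Now take a smooth cutoff $\vartheta$ that equals $1$ for $D\le\epsilon_0/4$ and $0$ for
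$D\ge\epsilon_0/2$. Define the periodic $C^1$ field $V(z)=\vartheta\,J(z,\psi_z;\eta-\psi_z)$,
with $V=0$ where $\psi_z=0$. The chain rule and Eqs.~(\ref{Jb}) and (\ref{J0}) yield
\begin{equation}
\dv V=\vartheta\,\langle e'[\psi_z]\zeta\rangle+O(\nu^2/L)=O(1/L).
\label{divV}
\end{equation}
The corrected excess energy of a window is
\begin{equation}
E(z)=\langle e[\eta]\rangle-\dv V-F_0,\qquad\text{and}\qquad \overline E\le F[\eta]-F_0 .
\end{equation}

\emph{Resonances in a window.} Let $Q$ be a Fourier multiplier given by a smooth function of
$L(|k|-1)$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. A multiplier whose $n$th
derivatives are $O(L^n)$ is bounded in $\|\cdot\|$ and $\|\cdot\|_*$, since these are Sobolev
norms in the variable $Lk$. This applies to $Q$, $\nabla Q$, $\Delta Q$, $(1-Q)/(L\hat b)$ and
$(1-k^2)Q/\hat b$. By the Cauchy-Schwarz inequality, the kernels of $Q$ and $\nabla Q$ have
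$L^1$ norm $O(\sqrt L)$. Thus
\begin{equation}
\|f-Qf\|+L\|(1+\Delta)Qf\|\le CL\|b*f\|,\qquad
\|Qf\|_\infty+\|\nabla Qf\|_\infty\le C\sqrt L\,\|f\|_\infty .
\label{Q}
\end{equation}

Set $z=0$. Along $\kappa\to0$, consider a sequence $f=Qu$ with $u$ real, $\|u\|_*\le C$ and
$\|b*u\|\le C\sqrt\kappa$. Take phases $\theta_j=k_j\cdot(x-x_0)$, where the star and the bounded
shift $x_0$ may depend on $\kappa$. After passing to a subsequence they converge, and
$fe^{-i\theta_j}$ converges weakly in $L^2(\omega_*)$ to an \emph{amplitude} $A_j(X)$. The
following properties hold.
\begin{enumerate}
\item[(R1)] $A_j$ depends only on $s_j=k_j^\perp\cdot X$. Note that $s_1+s_2+s_3=0$.
\item[(R2)] $f^2e^{-i\theta_1}\to2A_2^*A_3^*$, and cyclically, against continuous test functions
that are $o(\omega_*)$ at infinity.
\item[(R3)] $|\langle f^3\rangle|\le C$. If all amplitudes vanish, for all stars and
subsequences, then $\langle f^3\rangle\to0$.
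\end{enumerate}

For (R1), test $L(1+\Delta)f\to0$ against $\varphi(X)e^{-i\theta_j}$. This gives
$k_j\cdot\nabla A_j=0$.

For (R2) we may take $x_0=0$. Let $\varphi,\varphi'$ be band-limited Schwartz functions of $X$.
In the Fourier representation of $\int(\varphi f)(\varphi'f)e^{-i\theta_1}$, two wave vectors in
the annulus add up to $k_1$. They must lie within $C/L$ of $-k_2$ and $-k_3$, in either order.
The rescaled transform $L^{-2}\widehat{\varphi f}(-k_j+k'/L)$ converges boundedly to
$\widehat{\varphi A_j^*}(k')$. Dominated convergence proves (R2) for the test function
$\varphi\varphi'$, and such products span a dense set.

For (R3), normalize $\varphi$ and insert $1=\int\varphi(X-Y)^3d^2Y$. For each $Y$ we apply
Eq.~(\ref{schur}) with $g_1=\omega\,\varphi(X-Y)f$. The result is $O((1+|Y|)^{-4})$, which is
integrable. If all amplitudes vanish, then $L^{-2}\|\hat g_1\|_\infty\to0$ for each $Y$, and
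dominated convergence applies.

\subsection{Exclusion of all other structures}\label{sE}

We prove two local bounds. Each holds for $\kappa$ small enough, uniformly in $\eta$ and in
$\lambda\in[\lambda_f,\lambda_1]$.
\begin{enumerate}
\item[(A)] For every $\epsilon>0$ there is $c(\epsilon)>0$ such that $D\ge\epsilon$ implies
$E\ge c(\epsilon)$.
\item[(B)] There is $c_0>0$ such that, for every $\delta>0$ and some $\epsilon(\delta)>0$,
$D\le\epsilon(\delta)$ implies $E\ge c_0D^2-\delta\nu^2$.
\end{enumerate}
Both proofs are by contradiction. We set $z=0$ and take sequences with $\kappa\to0$, along which
$\lambda$ converges to a point of $[\lambda_*,\lambda_1]$. We write $a=a(\lambda)$ for the
limiting amplitude.

\emph{Proof of (A).} Suppose that $\limsup E\le0$. We must show that $D\to0$ along a
subsequence. By Eq.~(\ref{divV}), $\limsup\langle e[\eta]\rangle\le e_0$. Since $\eta$ is
bounded and $\int p=O(\kappa)$, it follows that $\|\nabla\eta\|^2+\Lambda\|b*\eta\|^2\le C$.

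Translate $\eta$ by a random vector distributed according to the window $\omega$. The laws of
these fields are tight in $L^2_{\rm loc}$. Any limit $\eta_\infty$ is translation invariant and
satisfies $b*\eta_\infty=0$, hence $\Delta\eta_\infty=-\eta_\infty$. For $s>0$, an integration by
parts gives
\[
\E\frac{|\nabla\eta_\infty|^2}{1+s+\eta_\infty}
=\E\,\eta_\infty\ln\frac{1+s+\eta_\infty}{1+s}.
\]
Lower semicontinuity of the kinetic energy and Fatou's lemma then give
$\E W(\eta_\infty)\le e_0$. By Sec.~\ref{sB}, $\eta_\infty$ is almost surely $0$ or a rigid
motion of $aS$.

Let $\mathcal P$ be a fixed smooth radial multiplier that equals $1$ near $|k|=1$ and is
supported in $\frac12<|k|<\frac32$. Since $\mathcal P(S^2)=2S$, the form of the limit implies
\begin{equation}
\|\mathcal P(\eta^2)-2a\eta\|\to0,\qquad
\langle\eta^3\rangle-2a\|\eta\|^2\to0,\qquad \limsup\|\eta\|^2\le6a^2 .
\label{loc}
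\end{equation}
By Eq.~(\ref{Q}), $\eta$ may be replaced by $f=Q\eta$ in averages of degree at most three. The
error is $O(L^{3/2}\sqrt\kappa)=o(1)$. If all amplitudes of $f$ vanish, then (R3) and
Eq.~(\ref{loc}) give $\|\eta\|\to0$, so $D\to0$.

Otherwise choose a star with a nonzero amplitude. The first relation in Eq.~(\ref{loc}) and (R2)
give $aA_1=A_2^*A_3^*$ and its cyclic versions. Thus $a|A_j|^2=(A_1A_2A_3)^*$ does not depend on
$j$. By (R1) it is constant along two directions, hence constant. It follows that $|A_j|=a$ and
\begin{equation}
A_1(s_1)A_2(s_2)A_3(-s_1-s_2)=a^3 .
\end{equation}
The measurable solutions of this Cauchy-Pexider equation are $A_j=ae^{i(c_j+\beta s_j)}$ with
$\sum_jc_j=0$. They are the amplitudes of a sequence $\psi\in\mathcal M$, suitably translated
and rotated by $\beta/L$. Therefore
$\limsup\|\eta-\psi\|^2\le6a^2-12a^2+6a^2=0$, and again $D\to0$.

\emph{Proof of (B).} Suppose that $D\to0$ and $E<c_0D^2-\delta\nu^2$, with $c_0$ the constant
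obtained below. Then $\nu>0$, and $\nu\to0$ because $\zeta$ is bounded. Write $\psi=\psi_0$. By
Eq.~(\ref{divV}), $E\ge\mathcal B-o(\nu^2)$, where
\begin{align}
\mathcal B&=\langle e[\eta]-e[\psi]-e'[\psi]\zeta\rangle
=\langle\mathcal K\rangle-\lambda\|\zeta\|^2+\Lambda\|b*\zeta\|^2+O(\kappa)\|\nabla\zeta\|^2,\\
\mathcal K&=\frac1{1+\eta}\Big|\nabla\zeta-\frac{\zeta\,\nabla\psi}{1+\psi}\Big|^2
\ge c|\nabla\zeta|^2-C\zeta^2 .
\end{align}
It follows that $\|\nabla\zeta\|^2+\Lambda\|b*\zeta\|^2\le C\nu^2$. Split $\zeta=Q\zeta+\zeta'$.
Equation~(\ref{Q}) gives $\sqrt L\,\|\zeta'\|=o(\nu)$.

We first convert $\mathcal K$ into a local potential. To avoid the singularity at $\eta=-1$, we
choose a smooth $r_1$ on $[-1,M]$ with $0\le r_1\le y^2/(1+y)$. We take it nonincreasing for
$y\le0$ and equal to $y^2/(1+y)$ for $y\ge-\frac34$, a range that contains the values of $\psi$.
Put $r=1-y+r_1$, so that $0<r\le1/(1+y)$, and let $l(y)=\int_0^yr$. Then
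$y\,l(y)=y^2-\frac12y^3+\tilde G(y)$. Here $\tilde G=G$ for $y\ge-\frac34$, and
$\tilde G''=2r_1+yr_1'\ge0$. Replacing $1/(1+\eta)$ by $r(\eta)$ in $e[\eta]$ gives
\begin{equation}
\mathcal K\ge\nabla\zeta\cdot\nabla l_1+\nabla\psi\cdot\nabla l_2,\qquad
l_1=l(\eta)-l(\psi)=O(\zeta),\qquad l_2=l_1-r(\psi)\zeta=O(\zeta^2).
\end{equation}

We integrate by parts, using $\Delta\psi=-\psi+O(\kappa)$ and Eq.~(\ref{Q}). Each derivative of
the window costs a factor $1/L$. Up to $o(\nu^2)$ we obtain
$\langle\nabla\psi\cdot\nabla l_2\rangle=\langle\psi l_2\rangle$ and
$\langle\nabla Q\zeta\cdot\nabla l_1\rangle=\langle\zeta l_1\rangle$. The remaining term is
\[
\nabla\zeta'\cdot\nabla l_1=r(\eta)|\nabla\zeta'|^2+\nabla\zeta'\cdot Z,\qquad
Z=r(\eta)\nabla Q\zeta+[r(\eta)-r(\psi)]\nabla\psi .
\]
The first part is nonnegative. Since $\|Z\|+\|\dv Z\|\le C\sqrt L\,\nu$, the second has average
$o(\nu^2)$.

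The sum $\zeta l_1+\psi l_2$ is the Taylor remainder of $y\,l(y)$ at $\psi$. Its cubic part is
negligible, because $\langle\zeta^3\rangle=\langle(Q\zeta)^3\rangle+o(\nu^2)=o(\nu^2)$ by (R3).
With $u=\zeta/\nu$ we thus have
\begin{equation}
\frac{\mathcal B}{\nu^2}\ge\big\langle(1-\lambda-\tfrac32\psi+\Gamma)u^2\big\rangle-o(1),\qquad
\Gamma=\int_0^1(1-s)\,\tilde G''(\psi+s\zeta)\,ds\ge0 .
\end{equation}
If $\psi=0$, the right side is at least $(1-\lambda_1)\|u\|^2-o(1)$, which suffices.

If $\psi\in\mathcal M$, let $A_j$ be the amplitudes of $Qu$ for the star and phases of $\psi$.
Put $u_A=\sum_jA_j(X)e^{i\theta_j}+\mathrm{c.c.}$ We treat the three terms in turn.
\begin{itemize}
\item Weak convergence gives $\|u\|^2=\|u_A\|^2+\|u-u_A\|^2+o(1)$.
\item Property (R2) gives $\langle\psi u^2\rangle=\langle\psi u_A^2\rangle+o(1)$.
\item We have $\Gamma u^2\ge\Gamma u_A^2+2\Gamma u_A(u-u_A)$. The bounded function $\Gamma$
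approaches $\frac12G''(aS)$ in measure. After expanding the latter in its Fourier series, the
cross term averages to $o(1)$.
\end{itemize}
Averaging over the fast phases, we find
\begin{equation}
\mathcal B/\nu^2\ge\int\omega\,\mathcal H(A(X))\,d^2X+(1-\lambda)\|u-u_A\|^2-o(1).
\label{last}
\end{equation}

Equation~(\ref{hess}) does not control the individual $\operatorname{Im}A_j$, so one more step
is needed. By (R1) we can expand $\operatorname{Im}A_j=\sum_n\beta_{jn}H_n(s_j)$ in normalized
Hermite polynomials. For $i\ne j$, Mehler's formula gives
$\int\gamma H_n(s_i)H_{n'}(s_j)=\delta_{nn'}\varrho_n$, with $\varrho_n=(-\frac12)^n$. Hence
\begin{equation}
\Big\|\sum_j\operatorname{Im}A_j\Big\|_\gamma^2
=\sum_n\Big[(1-\varrho_n)\sum_j\beta_{jn}^2+\varrho_n\Big(\sum_j\beta_{jn}\Big)^2\Big].
\end{equation}
The $n$th bracket has the eigenvalues $1-\varrho_n$ and $1+2\varrho_n$. They are at least
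$\frac34$, except for two zero modes at $n=0$ and one at $n=1$. These are the translations and
the rotation, and the limit of Eq.~(\ref{orth}) says that $A$ is orthogonal to them.

Since $\omega\ge c\gamma$, the integral in Eq.~(\ref{last}) is at least
$c\sum_j\|A_j\|_\gamma^2$. Therefore $\mathcal B/\nu^2\ge c_0\|u\|_\gamma^2-o(1)$, with $c_0$
independent of $\delta$ and of the sequence. This is the desired contradiction.

\emph{Sum over windows.} Take $\delta_1=c_0/2C_0$ and $\epsilon_1=\epsilon(\delta_1)$. The
distance $D$ is uniformly bounded, so we can fix $t\in(0,1]$ with $tc_0D^2\le c(\epsilon_1)$. Put
$\epsilon_2=\min\{\epsilon_1,\epsilon(t\delta_1)\}$. For small $\kappa$, every window satisfies
\begin{equation}
E\ge t\,(c_0D^2-\delta_1\nu^2).
\end{equation}
For $D\ge\epsilon_1$ this follows from (A), and for $D\le\epsilon_2$ from (B). In between, (A)
gives $E\ge0$, so $E\ge tE$ and (B) applies with $\delta_1$. Averaging over $z$ and using
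Eq.~(\ref{chain}), we obtain
\begin{equation}
F[\eta]-F_0\ge\tfrac12tc_0\,\overline{D^2}.
\label{stab}
\end{equation}
Since $\gamma>0$, $D$ can vanish only if $\eta\in\mathcal M\cup\{0\}$. This proves
Eq.~(\ref{goal}).

By placing a compact perturbation of $\phi$ in ever larger commensurate boxes, one also sees that
the crystal is an infinite ground state in the sense of Ref.~\cite{ln}.

\subsection{Melting line and width of the SSC region}\label{sF}

The crystal is stationary under a rescaling of $1+\phi$, which gives
$I+2\Lambda[\hat v(0)\overline\phi+\overline{\phi\,(v*\phi)}]=0$. At the transition we also have
$F[\phi]=0$. Together these yield $\overline\phi=I/[2\Lambda\hat v(0)]>0$, and the proof of the
theorem is complete.

We now use $I\to6a_*^2\lambda_*$ and restore $k_m$. The coexisting densities $\rho_f$ of the
superfluid and $\rho_m$ of the crystal are
\begin{equation}
U\rho_f=\frac{k_m^2}{4\kappa}\big[\lambda_*+O(\kappa)\big],\qquad
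\frac{\rho_m-\rho_f}{\rho_f}=\big[3a_*^2+o(1)\big]\frac{\kappa}{\hat v(0)},
\label{ssc}
\end{equation}
with $0.058<3a_*^2<0.069$.

At a fixed mean density between $\rho_f$ and $\rho_m$, the theorem bounds the energy below by the
common tangent of the two phases. No state in a finite box attains this bound. Macroscopic
domains of the two phases approach it, since their interface has a negligible cost per unit area.
The interval is thus exactly the SSC region, and no intermediate modulated phase intervenes.

The crystal is a supersolid. Its superfluid fraction along a unit vector $n$ is
$f_s=\min_\theta\overline{\rho|n+\nabla\theta|^2}/\overline\rho$, with $\theta$
periodic~\cite{leggett,jpr}. The Cauchy-Schwarz inequality gives
$1/f_s\le\overline\rho\;\overline{\rho^{-1}}$. Since
$\overline{(1+aS)^{-1}}=1+6a^2(R+aR')$, at melting this bound tends to $1+6\lambda_*a_*^2$.
Hence $f_s>0.88$ there for small $\kappa$.

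These results can be compared with the single-mode theory of Ref.~\cite{source}. In our
variables its criterion $\tilde U=4\sqrt3\pi^2/7$ reads $4U\rho|\hat v(k_0)|/k_0^2=6/7$. Its
value $c_1=1/3$ corresponds to a Bragg amplitude $a=1/3$. That calculation omits the interaction
energy of the density harmonics at $\sqrt3k_0$ and $2k_0$. The omission was shown there to be
harmless for the bare van der Waals core, but these terms dominate near the clustering threshold.
For the potentials (\ref{v}) the superfluid remains the ground state well beyond $6/7$, and the
exact constants are those of Eq.~(\ref{numbers}).

\subsection{Accuracy of the mean-field description}

The mean-field equation of state becomes exact at high density. Suppose that
$|\hat v(k)|\le C(1+k)^{-3}$, as happens when $w$ and $d$ are smooth. Let $P$ be the
ground-state pressure of the Hamiltonian (\ref{H}) in a large periodic square, and let
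$P_{\rm MF}=-\min\Omega$. Then
\begin{equation}
P_{\rm MF}(\mu)\le P(\mu)\le P_{\rm MF}(\mu+C_vU),
\label{P}
\end{equation}
with $C_v$ independent of the size of the square. The first inequality follows from a coherent
trial state.

For the second we adapt the particle-splitting argument of Refs.~\cite{ll,lewin}. In any
$N$-body state, assign each particle at random to one of two groups. Let $n_1$ and $n_2$ be twice
their empirical densities. Let $\tilde\rho$ be the mean of $n_1$ conditioned on the assignment
and on the positions of the second group. The Hoffmann-Ostenhof inequality~\cite{ho}, applied to
the conditional wave function, bounds the kinetic energy below by
$\frac12\E\int|\nabla\sqrt{\tilde\rho}|^2$.

Let $v_-$ have Fourier coefficients $\max(-\hat v,0)$. Let $\mathcal D$ and $\mathcal D_-$ be
the quadratic forms of the periodized $v$ and $v_-$. A conditional mean is the best quadratic
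predictor, so
\begin{equation}
2\,\E\sum_{i<j}v(x_i-x_j)+2Nv(0)=\E\mathcal D(n_1)
\ge\E\mathcal D(\tilde\rho)-\E\mathcal D_-(n_1-n_2)
=\E\mathcal D(\tilde\rho)-4Nv_-(0).
\end{equation}
Since $\E\int\tilde\rho=N$, this proves Eq.~(\ref{P}) for any $C_v\ge v(0)+2v_-(0)$.

The product $UP_{\rm MF}$ depends only on $\mu$. Its thermodynamic limit is given by the theorem,
because a large square accommodates the crystal with a vanishing strain. Now let $U\to0$ at fixed
$v$. By convexity of the pressure, the exact $U\rho$ rises from $U\rho_f$ to $U\rho_m$ across any
window centered at the transition whose width in $\mu$ satisfies $U\ll\Delta\mu\ll1$.

\section{Concluding remarks}

We have determined the mean-field freezing transition of ultrasoft bosons near the clustering
threshold, without assuming the structure of the solid. The superfluid coexists with a perfect
triangular supersolid, and every other state has a higher grand potential. To leading order, the
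melting line, the Bragg amplitude and the width of the SSC region depend on the potential only
through $k_m$, $\kappa$ and $\hat v(0)$. For this class of potentials, the result settles the
order of the transition and the periodicity of the adjacent solid, both left open in
Ref.~\cite{ln}.

The result has three limitations. First, the threshold $\kappa_0$ comes from a compactness
argument and is not explicit, so for a bare soft core we obtain only the bound (\ref{general}).
Second, the crystal is identified only from melting up to $\lambda=0.936$. Third, Eq.~(\ref{P})
does not establish a strict discontinuity in the many-body problem at finite density, nor does it
describe the commensurability lobes found at small cluster occupancy~\cite{cinti,source}.

\end{document}
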